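\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\am}{\mathfrak{a}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\ph}{\varphi}

\begin{document}
\title{Resolution of Rotating Geodesic Flows\\ into Circular Peakons}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the large-time behavior of rotationally symmetric solutions of
the Euler-Poincar\'e equation for $H^1$ geodesic flow in the plane.
Simulations by Holm, Putkaradze and Stechmann [2004] suggested that these
solutions always break up into concentric circular peakons. We prove this for
every conservative weak solution with finite energy and with angular momentum
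of bounded total variation. There is no condition on size or sign, and the
solution may break or collapse to the center. The convergence holds in $H^1$:
all of the energy ends up in expanding peakons, with radii
$q_j\sim(3c_jt/2)^{2/3}$. The theorem extends to radial flows in every
dimension $n\ge2$. We also construct global weak solutions of this kind. The
proof rests on an identity showing that the curvature of the fronts moves
energy only from lower to higher eigenvalues of the Camassa-Holm spectral
problem.
\end{abstract}
\tableofcontents

\section{Introduction and overview}

\subsection*{Geodesic flow with rotational symmetry}

In the framework of Arnold [1966] \cite{Ar} and Holm, Marsden and Ratiu [1998]
\cite{HMR}, the velocity of an $H^1$ geodesic on the diffeomorphisms of $\R^n$
obeys the {\bf Euler-Poincar\'e equation}
\begin{equation}\label{EP}
\partial_t\mathbf m+\mathbf u\cdot\nabla\mathbf m+\nabla\mathbf u^T\cdot\mathbf m
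+\mathbf m\operatorname{div}\mathbf u=0,\qquad \mathbf m=\mathbf u-\Delta\mathbf u .
\end{equation}
We take $n\ge2$ and
$\mathbf u=u(r,t)\,\hat{\mathbf r}+w(r,t)\,\hat{\boldsymbol\phi}$, with $w=0$
unless $n=2$. We put $s=(n-1)/2$, and $\|\mathbf u\|^2$ denotes the squared
$H^1$ norm divided by the area of the unit sphere. A radial {\bf peakon} of
radius $q$ is a multiple of the Green's function
\[
G(r,q)=(rq)^{1-n/2}I_{n/2}(\min(r,q))\,K_{n/2}(\max(r,q)).
\]

\subsection*{Earlier work}

Holm, Putkaradze and Stechmann [2004] \cite{HPS} showed that finite sums of
rotating circular peakons form invariant manifolds of (\ref{EP}) in the plane.
They also observed numerically that other symmetric data split into such
peakons. Later analysis has concentrated on smooth solutions and their
breakdown. Chae and Liu [2012] \cite{CL} proved local existence. Li, Yu and
Zhai [2013] \cite{LYZ} found radial solutions that blow up, and proved global
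existence when the momentum points outward. Bauer, Preston and Valletta [2023]
\cite{BPV} gave a general mechanism for radial breakdown. Luo, Yin and Zheng
[2026] \cite{LYZh} proved blow-up in the presence of rotation.

On the line, (\ref{EP}) is the integrable equation of Camassa and Holm [1993]
\cite{CH}. There Eckhardt and Teschl [2013] \cite{ET} proved the splitting into
peakons for integrable momentum, by the inverse spectral transform. No such
transform is known for the radial equations with $n\ge2$, and we know of no
published proof of the splitting for them.

\subsubsection*{Problem statement: Emergence of peakons from general data}

We show that the manifolds of peakons describe the final state of every
conservative solution, in the sense defined in Section \ref{s2}. For a solution
of energy $E$, Theorem \ref{main} provides numbers $c_1\ge c_2\ge\dots\ge0$ with
$E=2\sum c_j^2$, and radii $q_j(t)\sim(\frac{n+1}2c_jt)^{2/(n+1)}$ for those
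$c_j$ that are positive, such that
\[
\lim_{N\to\infty}\lim_{t\to\infty}
\Big\|\mathbf u(t)-\sum_{j\le N}2c_jq_j^s\,G(\cdot,q_j)\,\hat{\mathbf r}\Big\|=0 .
\]
Theorem \ref{exist}, in the appendix, constructs a global conservative weak
solution from all finite-energy data with
$\int(1+r)|m_\phi|\,r\,dr<\infty$. These include the Gaussian profiles and the
rotating peakons of \cite{HPS}.

We multiply the radial momentum by a weight that suppresses the center, and
follow the eigenvalues of the corresponding Camassa-Holm operator. Following
eigenvalues under a perturbation is a classical idea; see Kaup and Newell [1978]
\cite{KN}. In our problem the perturbation has size $1/t$ and is not integrable
in time. The new point is that its leading part has a sign, which is displayed in
(\ref{Jpos}) and (\ref{Qpos}).

\section{Conservative solutions and their energy}\label{s2}

\subsection*{Nonlocal form of the equations}

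Primes denote $\partial_r$. Set
\[
y=\frac{r^n}{n},\quad v=r^{2s}u,\quad D=v_y,\quad V=r^{-4s},\quad
L=V-\partial_y^2,\quad \sigma=r(w/r)' .
\]
Then $u^2=Vv^2$, $m_r=u-D'=r^{2s}Lv$ and
$\|\mathbf u\|^2=\int(u^2+D^2+w^2+\sigma^2)\,dy$. The angular momentum is the
measure $\ell=r^2m_\phi\,dr$, and
\begin{equation}\label{wl}
w(r)=\int G(r,z)\,z^{-1}d\ell(z).
\end{equation}
We regard measures as distributions in $y$. The components of (\ref{EP}) are
$\ell_t+(v\ell)_y=0$ and
\begin{equation}\label{force}
(Lv)_t+v(Lv)_y+2DLv=\cF,\qquad
\cF=-\ell\Big(\frac wr\Big)_y=\frac{(\sigma^2-w^2)_y}2+\frac{w^2+2\sigma^2}{2y}.
\end{equation}
The radial equation is equivalent to $L(v_t+vv_y)=-(\frac12D^2+u^2)_y+\cF$.

Energy may concentrate when a wave breaks. As in Bressan and Constantin [2007]
\cite{BC}, we therefore replace $D^2dy$ by a measure $\nu=D^2dy+\vartheta$ on
$[0,\infty)$, with a {\bf defect} $\vartheta\ge0$. The radial and rotational
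energies are $\mu=\nu+u^2dy$ and $\mu_w=(w^2+\sigma^2)dy$. Define
\begin{align*}
S[\Xi]&=\int\Xi_y\big(\tfrac12d\nu+u^2dy\big)+S_w[\Xi],\\
S_w[\Xi]&=\int\Big(\Xi_y\frac{w^2-\sigma^2}2+\Xi\,\frac{w^2+2\sigma^2}{2y}\Big)dy ,
\end{align*}
and let $S_<$, $S_>$ be the same integrals over $[0,y)$ and $(y,\infty)$.
The functions $G_0=r^{n/2}I_{n/2}(r)$ and $G_\infty=r^{n/2}K_{n/2}(r)$ are
annihilated by $L$ and have unit Wronskian in $y$. Inverting $L$ gives the
acceleration $\cA$, and differentiating gives $\cC=\cA_y-\nu/2$:
\begin{equation}\label{AC}
\begin{aligned}
\cA&=G_\infty S_<[G_0]+G_0S_>[G_\infty],\\
\cC&=u^2+\tfrac12(w^2-\sigma^2)+\partial_yG_\infty\,S_<[G_0]+\partial_yG_0\,S_>[G_\infty].
\end{aligned}
\end{equation}

\paragraph{Definition.}
A {\bf conservative solution} consists of a continuous function $v(y,t)$,
$t\ge0$, with $v(0,t)=0$, and of measures $\nu(t)\ge D^2dy$ and $\ell(t)$ whose
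restrictions to $(0,\infty)$ are vaguely continuous in $t$. We require that
the total variation of $\ell(t)$ be bounded, that $\mu+\mu_w$ have constant
finite mass $E$, and that in distributions on $y>0$
\begin{equation}\label{sys}
v_t+vv_y=\cA,\qquad \nu_t+(v\nu)_y=2\cC D,\qquad \ell_t+(v\ell)_y=0 .
\end{equation}

If $\vartheta(t)=0$ for almost every $t$, this is a weak solution of (\ref{EP})
that conserves energy locally. The solutions constructed in the appendix have
this property, but the resolution theorem does not need it. For Lipschitz
solutions with $\vartheta=0$, the second equation follows from the first.

Both $\cA$ and $\cC$ are locally bounded on $y>0$. With $P=u^2-\cC$,
equations (\ref{AC}) and (\ref{sys}) give
\begin{gather}
D_t+(vD)_y=\tfrac12\nu+\cC,\qquad V(v_t+vv_y)+(u^2)_y-\cC_y=\cF,\label{local}\\
\mu_t+\big(v(\nu+2P)\big)_y=2v\cF.\label{energy}
\end{gather}
Constants below may depend on $n$, $E$ and the bound on $\ell$.

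\subsection*{The far field}

Define the local amplitude by
$\am(r)^2=\int e^{-|r-z|/4}\,d(\mu+\mu_w)(z)$, where $z$ is the radius. For
$r\ge1$ the Sobolev inequality gives $|r^su|\lesssim\am\lesssim1$. The
asymptotics of the Bessel functions in (\ref{wl}) and (\ref{AC}) give
$|w|+|\sigma|\lesssim r^{-2}$ and
\begin{equation}\label{far}
d\mu_w\lesssim r^{-3}dr,\qquad
r^{2s}P=\frac14\int e^{-|r-z|}(d\nu+2u^2dy)+O\Big(\frac{\am^2}r+r^{-3}\Big).
\end{equation}
A distant peakon moves at nearly constant speed in the variable
$x=r^{1+s}/(1+s)$. Fix a large time $\tau$ and put $\xi=x/\tau$. Let $\Theta$
be a smooth function of $(\xi,t/\tau)$ that vanishes near $\xi=0$ and is
constant for large $\xi$. By (\ref{energy}) and (\ref{far}), for $t\le\tau$,
\begin{equation}\label{flux}
\frac d{dt}\int\Theta\,d\mu=\int\Theta_t\,d\mu
+\frac1\tau\int\Theta_\xi\,r^su\,(d\nu+2P\,dy)+O(\tau^{-2}).
\end{equation}
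Take $\Theta=\Theta_0(\xi-C_0t/\tau)$, where $\Theta_0$ increases from $0$ to $1$
on $[\frac12,1]$. The $r$-derivative of $\Theta_\xi$ tends to zero uniformly as
$\tau\to\infty$. Hence the last integral is at most $C\int\Theta_\xi\,d\mu+o(1)$.
Choosing $C_0>C$ and $X=C_0+1$, we obtain
\begin{equation}\label{cone}
\sup_{t\le\tau}\ \mu(t)\{x\ge X\tau\}\to0\qquad(\tau\to\infty).
\end{equation}

\subsection*{Escape from the center}

We use a multiplier, in the manner of Morawetz [1968] \cite{Mo}. Let
$\Xi\in C_c^\infty[0,\infty)$ with $\Xi(0)=0$, and multiply the first equation
of (\ref{sys}) by $L\Xi$. There is no boundary term, because $v^2\le Ey$. Since
$\int\cA\,L\Xi\,dy=S[\Xi]$, we get
\begin{equation}\label{virial}
\begin{aligned}
\frac d{dt}\int vL\Xi\,dy={}&\frac12\int\Xi_y\,d\nu
+\int\Big[\Big(\frac32\Xi_y-\frac{2s}n\frac\Xi y\Big)u^2-\frac12\Xi_{yyy}v^2\Big]dy\\
&+\int\Big[\frac12\Big(\Xi_y+\frac\Xi y\Big)w^2+\Big(\frac\Xi y-\frac12\Xi_y\Big)\sigma^2\Big]dy .
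\end{aligned}
\end{equation}
Consider $\Xi=y(y+y_0)^{3s/(2n)-1}$. It satisfies
\[
\frac{3s}{2n}\frac\Xi y\le\Xi_y\le\frac\Xi y,\qquad
|\Xi_{yyy}|v^2\lesssim y_0^{-2/n}\,\frac\Xi y\,u^2 .
\]
For a large fixed $y_0$, the integrand in (\ref{virial}) therefore dominates a
multiple of $(1+r)^{-1-s/2}d(\mu+\mu_w)$. Cut $\Xi$ off smoothly on
$Z\le r\le2Z$. This costs $O(Z^{-1-s/2})$ on the right, and the Cauchy-Schwarz
inequality gives $|\int vL\Xi\,dy|\lesssim Z^{(1+s)/2}$. Integration in time
yields the estimate we need.

\begin{proposition}\label{mor}
For $\tau\ge1$ and $Z=\tau^{2/(n+2)}$,
\[
\int_0^\tau\!\!\int(1+r)^{-1-s/2}\,d(\mu+\mu_w)\,dt\lesssim Z^{(1+s)/2}=\tau Z^{-1-s/2}.
\]
\end{proposition}

\section{The spectral problem on the line}\label{s3}

\subsection{Sum rules}

A {\bf state} is a function $U\in H^1(\R)$ together with a finite measure
$\upsilon\ge0$. Put $m=U-U''$, $A=U-U'$ and $B=U+U'$. On pairs
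$(f,g)\in H^1(\R)\oplus L^2(\upsilon)$, with squared norm
$\int(f'^2+f^2/4)\,dr+\int g^2d\upsilon$, let $T$ be the self-adjoint operator
with quadratic form
\[
\int(Uf^2+2U'ff')\,dr+2\int fg\,d\upsilon .
\]
This is the operator of the conservative Camassa-Holm flow, with the spectral
parameter inverted; see Eckhardt and Kostenko [2017] \cite{EK}. The map
$f\mapsto f/2+f'$ is unitary onto $L^2(\R)$. It turns the first block of $T$ into
the kernel $B(\max(r,z))e^{-|r-z|/2}$. The unit vector
$\ee_r=(e^{-|\cdot-r|/2},0)$ represents evaluation of $f$ at $r$. Consequently
\begin{equation}\label{HS}
\tr T^2=2\int(U^2+U'^2)\,dr+2\upsilon(\R).
\end{equation}
The peakon $U=ce^{-|r-q|}$ has $T=2c\,\ee_q\otimes\ee_q$. If $\upsilon=0$, then
$\|T\|\lesssim\sup_{|I|=1}\|U\|_{H^1(I)}$, the supremum being over unit intervals.

Let $(f_j,g_j)$ be an orthonormal eigenbasis, kernel included. Thus
\begin{equation}\label{eig}
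\lambda_j(f_j/4-f_j'')=mf_j+g_j\upsilon,\qquad \lambda_jg_j=f_j\quad\upsilon\text{-a.e.}
\end{equation}
Define
\[
a_j=\lambda_j(f_j/2-f_j')=Af_j+\tilde a_j,\qquad
b_j=\lambda_j(f_j/2+f_j')=Bf_j+\tilde b_j .
\]
Since $m=A+A'=B-B'$, equation (\ref{eig}) integrates to
\begin{equation}\label{ab}
\begin{aligned}
\tilde a_j(r)&=\int_{-\infty}^re^{(z-r)/2}\big[A(f_j/2-f_j')\,dz+g_j\,d\upsilon\big],\\
\tilde b_j(r)&=\int_r^\infty e^{(r-z)/2}\big[B(f_j/2+f_j')\,dz+g_j\,d\upsilon\big].
\end{aligned}
\end{equation}
As functionals of $(f/2+f',g)$, the values $f(r)$ and $\tilde a(r)$ depend only on
the restriction to $(-\infty,r)$, while $\tilde b(r)$ depends only on the
restriction to $(r,\infty)$. Apply Parseval's identity to this observation and to
its mirror image. For almost every $r$, the sequences $(f_j)$, $(\tilde a_j)$,
$(\tilde b_j)$ are then mutually orthogonal, with squared norms
\[
1,\qquad \alpha=\int_{-\infty}^re^{z-r}(A^2dz+d\upsilon),\qquad
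\beta=\int_r^\infty e^{r-z}(B^2dz+d\upsilon).
\]
In particular $\sum\lambda_jf_j^2=A+B=2U$. For the Wronskians
$W_{jl}=b_ja_l-a_jb_l=\lambda_j\lambda_l(f_j'f_l-f_jf_l')$, Lagrange's identity gives
\begin{equation}\label{Gamma}
\Gamma:=\tfrac12\sum_{j,l}W_{jl}^2=\alpha\beta+A^2\beta+B^2\alpha .
\end{equation}

The projection onto $(r,\infty)$ has the matrix
\[
\Pi_{jl}=\int_r^\infty\big[(f_j/2+f_j')(f_l/2+f_l')\,dz+g_jg_l\,d\upsilon\big].
\]
It satisfies $\Pi a=0$ and $\Pi b=\tilde b$. Differentiating
$\tilde b_jf_l-f_j\tilde b_l$ with the help of (\ref{ab}) shows that
$b_jf_l-f_jb_l=-(\lambda_j-\lambda_l)\Pi_{jl}$. Hence the square-summable matrix
$N_{jl}=\lambda_j\Pi_{jl}+b_jf_l$ is symmetric. Since $a_j=\lambda_jf_j-b_j$,
\begin{equation}\label{WN}
W_{jl}=-(\lambda_j-\lambda_l)N_{jl}.
\end{equation}
It follows that
\begin{equation}\label{rule}
\sum_l(\lambda_j-\lambda_l)N_{jl}^2=-\sum_lN_{jl}W_{jl}
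=\lambda_ja_jb_j-Ab_j^2-Ba_j^2 .
\end{equation}

When $\upsilon$ has a density, again called $\upsilon$, set
\begin{gather*}
e_j=\lambda_j^2(f_j'^2+f_j^2/4)+\upsilon f_j^2,\\
I_j=\tfrac12\lambda_j(a_jb_j+\upsilon f_j^2)+\lambda_j^2U'f_jf_j',\qquad J_j=I_j-Ue_j .
\end{gather*}
Then $2J_j$ is the right side of (\ref{rule}) plus $\upsilon f_j^2(\lambda_j-2U)$.
Let $h$ be nondecreasing with $h(0)=0$, and write $h_j=h(\lambda_j)$. The function
$\lambda^2h(\lambda)$ is also nondecreasing. Symmetrizing in $j$ and $l$ gives
\begin{align}
\sum_jh_jJ_j&=\frac14\sum_{j,l}(h_j-h_l)(\lambda_j-\lambda_l)
\big(N_{jl}^2+\upsilon f_j^2f_l^2\big)\ge0,\label{Jpos}\\
Q_h&:=\sum_jh_j\big(\tfrac12\lambda_j-U\big)\lambda_j^2f_j^2\nonumber\\
&=\frac14\sum_{j,l}(h_j\lambda_j^2-h_l\lambda_l^2)(\lambda_j-\lambda_l)f_j^2f_l^2\ge0.\label{Qpos}
\end{align}
For $h(\lambda)=\lambda$, the first sum is at least $\Gamma/2$, and the second is
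\[
Q=\tfrac12\langle T^4\ee_r,\ee_r\rangle-U\langle T^3\ee_r,\ee_r\rangle .
\]
Finally, $\frac12(\tilde b_j-\tilde a_j)=\lambda_jf_j'-U'f_j$, and for
$\lambda_j\ne0$ equation (\ref{eig}) gives
\begin{equation}\label{null}
2I_j=\big(\tfrac12\lambda_j-U\big)\lambda_j^2f_j^2
-\tfrac12\big(\lambda_j^2f_j(\tilde b_j-\tilde a_j)\big)' .
\end{equation}

\subsection{States with weak interaction}

Let $\lambda_1^+\ge\lambda_2^+\ge\dots$ be the positive eigenvalues, padded with
zeros, and let $T_-$ be the negative part of $T$. Put
$\Gamma_*=\sup_{|I|=1}\int_I\Gamma\,dr$. Consider a family of states, indexed by
times tending to infinity, such that for some square-summable sequence $(c_j)$
\begin{equation}\label{hyp}
\sum_j(\lambda_j^+-2c_j)^2+\tr T_-^2\to0,\qquad \Gamma_*\to0 .
\end{equation}

The form of $T$ vanishes on $(0,g_j)$, so
$\lambda_j(\int g_j^2d\upsilon)^2\le\|T_-\|$ when $\lambda_j>0$. Together with
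(\ref{hyp}), this gives $\upsilon(\R)=\sum\lambda_j^2\int g_j^2d\upsilon\to0$.
Deleting $\upsilon$ changes $T$ by $o(1)$ in Hilbert-Schmidt norm and decreases
$\Gamma$. We may therefore assume $\upsilon=0$.

Now $(\alpha\beta)'=A^2\beta-B^2\alpha$, so $\alpha\beta\le\Gamma_*$ everywhere.
The function
\[
H=\alpha+\beta+2U^2=\int e^{-|r-z|}(2U^2+U'^2)\,dz
\]
has $H'=\beta-\alpha$. At each critical point $z$ we thus have
$\alpha=\beta\le\Gamma_*^{1/2}$. Hence $U-U(z)e^{-|\cdot-z|}\to0$ in
$H^1(z-2d,z+2d)$, uniformly over the critical points, provided $d\to\infty$
slowly enough.

Fix $\eta>0$. Choose a maximal $1$-separated set $\{z_i\}$ of critical points at
which $|U|\ge\eta$. Their number is bounded by the energy, and the local shape
just found forces their distances to be at least $2d$. On the complement of the
intervals $(z_i-d,z_i+d)$ we have $H\le2\eta^2+o(1)$. Indeed, $H$ is $o(1)$ on the
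boundary, vanishes at infinity, and obeys this bound at interior critical points.
So $U-\sum U(z_i)e^{-|\cdot-z_i|}$ has $H^1$ norm $O(\eta)+o(1)$ on every unit
interval, and
\[
\Big\|T-\sum_i2U(z_i)\,\ee_{z_i}\otimes\ee_{z_i}\Big\|\le C\eta+o(1).
\]
The $\ee_{z_i}$ are asymptotically orthonormal. By the min-max principle, the
eigenvalues $\lambda_j^+>2C\eta$ lie within $C\eta+o(1)$ of numbers $2U(z_i)$ with
distinct indices $i$. Letting $\eta\to0$ slowly, we obtain a point $q_j$ for each
$c_j>0$, with $U(q_j)\to c_j$ and $|q_j-q_l|\to\infty$ for $j\ne l$. We now expand
the square, using (\ref{HS}) and the identity
$\langle U,e^{-|\cdot-q|}\rangle_{H^1}=2U(q)$, as in Constantin and Strauss [2000]
\cite{CS}. The outcome is as follows.

\begin{proposition}\label{rigid}
Under {\rm(\ref{hyp})}, $\upsilon(\R)\to0$, and there are mutually diverging points
$q_j$ with $U(q_j)\to c_j$ such that, for every $N$,
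\[
\Big\|U-\sum_{j\le N}c_je^{-|\cdot-q_j|}\Big\|_{H^1}^2\to2\sum_{j>N}c_j^2 .
\]
Terms with $c_j=0$ are omitted. By {\rm(\ref{HS})}, the operators
$\sum_{j\le N}2c_j\,\ee_{q_j}\otimes\ee_{q_j}$ approximate $T$ in the same sense.
\end{proposition}

\section{Motion of the eigenvalues}\label{s4}

\subsection{Weighted states}

Let $\ph$ be a bounded Lipschitz weight supported in $r\ge1$, and put
$\omega=r^s\ph$. A conservative solution determines at each time the state
\[
m=U-U''=\omega m_r,\qquad \upsilon=\ph^2\vartheta .
\]
Call its operator $T_\ph$. Writing $U=\omega u+U_1$, we find
\begin{equation}\label{U1}
U_1-U_1''=(\ph'r^su)'+\ph'(r^su)'+s(s+1)r^{s-2}\ph u .
\end{equation}
With (\ref{HS}), this gives
\begin{equation}\label{trE}
\tr T_\ph^2=2\int\ph^2d\mu+O\big(\sup(|\ph'|+|\ph|/r)\big).
\end{equation}
The isometry $g\mapsto\ph g$ places all the $T_\ph$ on the space
$H^1\oplus L^2(\vartheta)$. There $T_\ph$ is linear in $\ph$, so (\ref{trE}) also
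bounds differences. If $M_\gamma$ multiplies both components by $\gamma(r)$, then
\begin{equation}\label{mult}
T_{\ph\gamma}=T_\ph M_\gamma=M_\gamma^*T_\ph,\qquad
\|M_\gamma-M_\gamma^*\|\lesssim\sup|\gamma'| .
\end{equation}

For a time horizon $\tau$, take $Z$ as in Proposition \ref{mor} and put
\begin{equation}\label{weight}
R=Z^{1-1/(20n)},\qquad \psi=(R/r)^s+1/\gamma,\qquad \ph=\chi/\psi .
\end{equation}
Here $\chi$ increases smoothly from $0$ to $1$ on $[1,2]$. The factor $\gamma$ is a
fixed smooth positive function of $\xi=x/\tau\ge0$, constant for large $\xi$, with
$0\le r\gamma'/\gamma\le s$. Constants may now depend on $\gamma$. These conditions
ensure that
\[
k_1:=r^{-2s}(r^s\psi)'\ge0,\qquad k_2:=-r^{-s}\psi'\ge0 .
\]
Let $\bar\ph=\min(1,(\max(r,1)/R)^s)$. The $i$-th derivative of $\ph$ is
$O(\bar\ph r^{-i})$ for $i\le2$.

\subsection{Derivation of equations}

We first suppose that $u$ is smooth and that $\vartheta=\varrho\,dy$ with $\varrho$
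smooth. We also cut $\ph$ off on a distant interval $[\Lambda,\Lambda+1]$. Both
restrictions are removed in Section \ref{rough}. Equations (\ref{sys}) and
(\ref{local}) become
\begin{equation}\label{smooth}
(Lv)_t+v(Lv)_y+2DLv+\tfrac12\varrho_y=\cF,\qquad \varrho_t+v\varrho_y+2D\varrho=0 .
\end{equation}
With $\upsilon=\omega^2\varrho$ and $\omega_1=\omega'-2s\omega/r$, they give
\begin{align*}
(\partial_t+u\partial_r+2u')m&=\omega_1um_r-\tfrac12\omega\varrho'+\omega r^{2s}\cF,\\
(\partial_t+u\partial_r+2u')\upsilon&=2\omega\omega_1u\varrho .
\end{align*}
A nonzero eigenvalue $\lambda$ is simple, since its eigenfunction is a decaying
solution of $\lambda^2(f/4-f'')=(\lambda m+\upsilon)f$. First-order perturbation
theory gives $\lambda\dot\lambda=\int(\lambda m_t+\upsilon_t)f^2dr$.

Let $\chi_0$ be a cutoff equal to $1$ on $[1,\Lambda+1]$ and supported in
$[\frac12,\Lambda+2]$, and put $\hat u=\chi_0u$. The transport terms contribute
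\[
\lambda^2\int(f/4-f'')(2\hat uf'-\hat u'f)\,dr=\lambda^2\int ff'(\hat u-\hat u'')\,dr .
\]
Since $u-u''=m_r+(2su/r)'$, we arrive at
\begin{equation}\label{ldot}
\lambda\dot\lambda=\int\mathcal I\,dr+S_w[\lambda\omega f^2],
\end{equation}
where
\begin{align*}
\mathcal I={}&\chi_0\lambda ff'(\lambda m_r+\omega\varrho)
+\lambda^2ff'\big[\chi_0(2su/r)'-2\chi_0'u'-\chi_0''u\big]\\
&+\omega_1u(\lambda m_r+2\omega\varrho)f^2+\tfrac12\lambda\omega'\varrho f^2 .
\end{align*}

Let $\chi_1\ge0$ be a cutoff equal to $1$ on $[3,\Lambda-1]$ and supported in
$[2,\Lambda]$. On its support put $K=1/\omega=r^{-s}\psi$ and
$\theta=\omega_1/\omega$. Then
\[
\theta+2s/r=-K'/K,\qquad \theta K=-k_1,\qquad -K'=k_1+2k_2 .
\]
By the eigenvalue equation, the four terms of $\mathcal I$ are there equal to
\[
\tfrac12K(\lambda ab)',\qquad \lambda^2ff'(2su/r)',\qquad
\theta u\big(e-(\lambda^2ff')'\big),\qquad -\tfrac12K'\lambda\upsilon f^2 .
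\]
Integrate the first and third by parts, and substitute $u=K(U-U_1)$. The leading
terms combine to $-K'I+\theta KUe=k_1J+2k_2I$. Using (\ref{null}), we obtain
\begin{equation}\label{split}
\begin{aligned}
\int\chi_1\mathcal I\,dr={}&\int\chi_1\big[k_1J+k_2(\tfrac12\lambda-U)\lambda^2f^2\big]dr\\
&+\int\chi_1\big[\lambda^2ff'\big((K'U_1)'-K''U\big)+k_1U_1e\big]dr\\
&+\int\big[\tfrac12(\chi_1k_2)'\lambda^2f(\tilde b-\tilde a)
+\chi_1'\big(\theta u\lambda^2ff'-\tfrac12K\lambda ab\big)\big]dr .
\end{aligned}
\end{equation}
Multiply by $h(\lambda)$ and sum over the eigenvalues. The first line is then
nonnegative, by (\ref{Jpos}) and (\ref{Qpos}).

\subsection{The remaining terms}

Normalize $|h|\le1$ on the spectrum, and let $|\cdot|_2$ be the $\ell^2$ norm over
the index $j$. The sum rules and (\ref{U1}) give, for $r\ge\frac12$,
\begin{gather*}
|U|+|\lambda f|_2+|\tilde a|_2+|\tilde b|_2\lesssim\bar\ph\am,\qquad
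|U'|+|\lambda f'|_2\lesssim\bar\ph\,(\am+r^s|D|),\\
|U_1|+|U_1'|\lesssim\bar\ph\am/r+e^{-|r-\Lambda|},\qquad
|\lambda\tilde a|_2+|\lambda\tilde b|_2\lesssim\bar\ph^2\am^2 .
\end{gather*}
For the last bound, multiply (\ref{ab}) by $\lambda_j$ and apply Minkowski's
inequality. The integrands become $Aa_j\,dz+f_j\,d\upsilon$ and
$Bb_j\,dz+f_j\,d\upsilon$. On a unit interval, $r^sD$ has $L^2$ norm $O(\am)$ and
$\upsilon$ has mass $O(\bar\ph^2\am^2)$.

\paragraph{Slowly varying coefficients.}
We have $|K'|+k_1+k_2\lesssim r^{-1-s}/\bar\ph$ and
$|K''|+|k_2'|\lesssim r^{-2-s}/\bar\ph$. The last two lines of (\ref{split})
therefore sum to
\begin{equation}\label{rem}
O\Big(\int_{1/2}^\infty r^{-2-s}\bar\ph^2\am^2\,dr\Big)+o(1),
\end{equation}
where $o(1)\to0$ as $\Lambda\to\infty$, uniformly in $t$.

\paragraph{Cutoff zones.}
In $\int(1-\chi_1)\mathcal I\,dr$ write $m_r=u-D'$. Two terms contain $D'$. We
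integrate $\omega_1u\lambda D'f^2$ by parts directly. For the other, put
$\varsigma=\lambda f'-\omega Df$. Since $U'-\omega D=U_1'+\omega_1u$, we have
$|\varsigma|_2\lesssim\bar\ph\am$. The eigenvalue equation gives
\begin{align*}
\lambda ff'(\omega\varrho-\lambda D')={}&-\big[\lambda Df(\varsigma+\tfrac12\omega Df)\big]'
+(\lambda Df'+\omega\varrho f)\varsigma\\
&+\lambda Df^2\big(\tfrac14\lambda-\omega u-\tfrac12\omega'D\big).
\end{align*}
After one more integration by parts, every term is at most quadratic in
$(D,\lambda f')$ or is linear in $\varrho$, with bounded coefficients. The bounds
above give $O(R^{-2s}\am(1)^2)$ from the inner zone and $O(\Lambda^{-s})$ from the
outer one. Both are of the form (\ref{rem}).

By Proposition \ref{mor}, the integral in (\ref{rem}) contributes over $[0,\tau]$
at most
\[
CR^{-\min(2s,\,1+s/2)}Z^{(1+s)/2}.
\]
This is a negative power of $\tau$ for every $n\ge2$.

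\paragraph{Rotation.}
Here $n=2$, $\tau=Z^2$, $R=Z^{39/40}$ and $\bar\ph^2\le r/R$ for $r\ge1$. The last
term of (\ref{ldot}) sums to at most
\[
CR^{-1}\int_1^\infty r^{1/2}\big(\am+r^{1/2}|D|\big)\,\frac{d\mu_w}{dr}\,dr .
\]
For $r\le Z^{2/3}$, (\ref{far}) gives
$d\mu_w/dr\lesssim r^{-3/2}(d\mu_w/dr)^{1/2}$. That part is thus at most
$CR^{-1}Z^{1/6}\int_1^\infty r^{-5/4}\am^2dr$, whose time integral is
$O(Z^{11/12}/R)$. For $r\ge Z^{2/3}$, (\ref{far}) and the Cauchy-Schwarz inequality
give $CR^{-1}Z^{-4/3}$, whose time integral is $O(Z^{2/3}/R)$. Both are negative
powers of $\tau$.

\subsection{Passage to weak solutions}\label{rough}

Mollify $v$, $\nu$ and $\cC$ in $y$ at scale $\epsilon$, and put
$\varrho_\epsilon=\nu_\epsilon-D_\epsilon^2\ge0$. On $[\frac12,\Lambda+2]$ the
functions $v_\epsilon$, $\varrho_\epsilon$ are smooth in $r$ and Lipschitz in $t$.
By (\ref{sys}) and (\ref{local}) they satisfy the two equations (\ref{smooth}) with
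the additional right sides
\[
-\partial_y\mathcal R_1+\mathcal R_4,\qquad
\partial_y\mathcal R_2+\mathcal R_3-2D_\epsilon\mathcal R_1 .
\]
Here
\[
\mathcal R_1=\big(v_\epsilon D_\epsilon-(vD)_\epsilon\big)_y,\quad
\mathcal R_2=v_\epsilon\nu_\epsilon-(v\nu)_\epsilon,\quad
\mathcal R_3=2(\cC D)_\epsilon-2\cC_\epsilon D_\epsilon,
\]
and $\mathcal R_4$ is the error in the second equation of (\ref{local}).

The terms $\mathcal R_3$ and $\mathcal R_4$ tend to zero locally in $L^1$ and
$H^{-1}$, respectively. The Friedrichs commutator bound gives
$\|\mathcal R_1\|_{L^1}\lesssim\|D\|_{L^2}^2$, and then $\mathcal R_1\to0$ in $L^1$
by density. On intervals of length $\epsilon$ the oscillation of $v$ is
$o(\epsilon^{1/2})$, while $\|\nu_\epsilon\|_{L^2}\lesssim\epsilon^{-1/2}$. Hence
$\mathcal R_2\to0$ in $L^2$. All four norms are bounded uniformly in $t$ and
$\epsilon$.

The two terms with $\mathcal R_1$ enter $\lambda\dot\lambda$ in the combination
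\[
\int\mathcal R_1\,(\lambda\omega'f^2+2\omega f\varsigma)\,dr,
\]
whose coefficient is bounded. The other errors are paired with functions bounded
in $H^1$. If $h$ is continuous and vanishes near $0$, only boundedly many
eigenvalues occur. The errors then disappear as $\epsilon\to0$, by dominated
convergence in $t$.

The spectral quantities converge as well. Up to its kernel, $T$ is unitarily
equivalent to the operator on $H^1\oplus H^1$ whose first block is the form
$\int mf^2$, whose off-diagonal blocks are the square root of the operator with
form $\int f^2d\upsilon$, and whose last block is zero. The equivalence fixes each
$\ee_r$. These blocks converge in norm, because $U_\epsilon\to U$ in $H^1$ and
$\upsilon_\epsilon\to\upsilon$ weakly on a fixed compact set. So the eigenvalues
and $Q$ converge, and (\ref{Gamma}) shows that $\Gamma$ converges locally in $L^1$.

A general $h$ is a bounded pointwise limit, almost everywhere, of such functions.
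For $h(\lambda)=\lambda$ the approximation can be taken uniform. It then preserves
the first line of (\ref{split}) in the limit, since $\sum|J_j|$ is locally bounded
in $L^1$, uniformly in $\epsilon$. Finally we let $\Lambda\to\infty$, and the states
converge in the norm (\ref{HS}). This establishes the monotonicity law.

\begin{proposition}\label{mono}
There is $\delta=\delta(n)>0$ with the following property. Let $\ph$ be given by
{\rm(\ref{weight})}, and let $0\le t'\le t''\le\tau$. If $h$ is nondecreasing,
$h(0)=0$, $|h|\le1$ and $\Phi(\lambda)=\int_0^\lambda zh(z)\,dz$, then
\begin{equation}\label{m1}
\big[\tr\Phi(T_\ph)\big]_{t'}^{t''}\ge-C\tau^{-\delta},
\end{equation}
with $C$ independent of $h$. Moreover,
\begin{equation}\label{m2}
\tfrac13\big[\tr T_\ph^3\big]_{t'}^{t''}\ge
\int_{t'}^{t''}\!\!\int_3^\infty\big(\tfrac12k_1\Gamma+k_2Q\big)\,dr\,dt-C\tau^{-\delta}.
\end{equation}
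\end{proposition}

\section{Emergence of the peakons}

In this section $\delta>0$ may decrease from line to line.

\subsection{Convergence of the spectrum}

Let $\ph_i$ be the weight (\ref{weight}) with $\gamma=1$ and $\tau=2^{i+2}$.
Proposition \ref{mor} provides $t_i\in[2^i,2^{i+1})$ at which the energy in
$r\le\sqrt{RZ}$ is $O(2^{-\delta i})$. Outside that ball, $1-\ph_i$, $1-\ph_{i-1}$ and
the mass of $\mu_w$ are also $O(2^{-\delta i})$. By (\ref{trE}), at time $t_i$,
\begin{equation}\label{jump}
\|T_{\ph_i}-T_{\ph_{i-1}}\|_{HS}\lesssim2^{-\delta i},\qquad \tr T_{\ph_i}^2\to2E .
\end{equation}
From now on, $\ph=\ph_i$ and $T(t)=T_{\ph_i}(t)$ for $t_i\le t<t_{i+1}$.

Apply (\ref{m1}) on $[0,t]$, with the weight $\ph_i$ and $h=-1_{\lambda<0}$. Since
$\ph_i\to0$ pointwise, (\ref{trE}) gives
\[
\tr T_-(t)^2\le\tr T_{\ph_i}(0)^2+o(1)\to0 .
\]
Thus the incoming energy disappears.

Next take $h=1_{\lambda>\kappa}$, and use
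\[
\sum_{j\le N}(\lambda_j^+)^2=\inf_{\kappa>0}
\Big[N\kappa^2+\sum_j\big((\lambda_j^+)^2-\kappa^2\big)_+\Big].
\]
Add (\ref{m1}) over the intervals $[t_i,t_{i+1}]$. The changes of weight are
controlled by (\ref{jump}), because ordered eigenvalues are Lipschitz in $\ell^2$
with respect to the Hilbert-Schmidt norm. For $t\le t'$ we get
\begin{equation}\label{major}
\sum_{j\le N}\lambda_j^+(t')^2\ge\sum_{j\le N}\lambda_j^+(t)^2-Ct^{-\delta},
\qquad\text{uniformly in }N .
\end{equation}
Each partial sum therefore converges, and $\lambda_j^+(t)\to2c_j$ for some
$c_1\ge c_2\ge\dots\ge0$. Let $t'\to\infty$ and then $N\to\infty$ in (\ref{major}).
This gives $\limsup_t\sum_j\lambda_j^+(t)^2\le4\sum c_j^2$, so the convergence holds
in $\ell^2$.

We have proved the first half of (\ref{hyp}). In particular $\tr T^2$ converges,
and (\ref{jump}) identifies its limit. With (\ref{trE}) we conclude that
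\begin{equation}\label{core}
E=2\sum_jc_j^2,\qquad \int(1-\ph^2)\,d\mu+\int d\mu_w\to0\quad(t\to\infty).
\end{equation}

\subsection{Resolution at most times}

The trace of $T^3$ converges too. So the left side of (\ref{m2}), taken on
$[t_i,t_{i+1}]$ with the weight $\ph_i$, tends to zero. Here
$k_1=sr^{-1-s}$ is a constant multiple of $1/x$. Hence
\[
\int_{t_i}^{t_{i+1}}\!\!\int_{r\ge3,\ x\le2^{i+4}X}\Gamma\,dr\,dt=o(2^i).
\]
On unit intervals not contained in this region, $\int\Gamma\,dr\to0$ uniformly. Near
the center this holds because $\bar\ph\to0$, and far away it follows from
(\ref{cone}). Therefore $\Gamma_*(t)\to0$ along a set of times of density one, which
we call {\bf good times}.

Proposition \ref{rigid} applies along the good times. By (\ref{U1}) and
(\ref{core}), its decomposition of $U$ also holds for $r^su$ on $r\ge1$, and the
mass of $\vartheta$ tends to zero.

\subsection{Resolution at all times}

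It remains to exclude rare late collisions. We do so by showing that position
divided by time converges to velocity, as in the method of asymptotic observables
of Enss [1983] \cite{En}. Let $\zeta(\xi)$ be smooth, concave and nondecreasing, equal
to $\xi$ on $[0,X+1]$ and constant beyond $X+2$. We regard it as a function of $r$,
through $\xi=x/\tau$, and extend it by zero to $r<0$. Then $\sup|\zeta'|\to0$ as
$\tau\to\infty$. Put $C_4=\sum c_j^4$.

\paragraph{A second moment.}
Let $\zeta_\eta$ be a smooth function that vanishes near $\xi=0$, is eventually
constant, and satisfies $|\zeta_\eta-\zeta|\le\eta$ and
$|\partial_\xi\zeta_\eta|\le1$. Put $Y(t)=\int\zeta_\eta^2\,d\mu$. Then $Y(0)\to0$,
and $\tau\dot Y$ is bounded by (\ref{flux}).

For $r^su=ce^{-|r-q|}$, the leading term of $r^{2s}P$ in (\ref{far}) is
$c^2(e^{-|r-q|}-\frac12e^{-2|r-q|})$. Such a peakon has energy $2c^2$ and total flux
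$2c^3$. The flux is continuous in the energy norm. So for fixed $\epsilon>0$, at good
times in $[\epsilon\tau,\tau]$,
\begin{gather*}
Y=2\sum_jc_j^2\zeta_\eta(q_j)^2+o(1),\\
\tau\dot Y\le4\sum_jc_j^3|\zeta_\eta(q_j)|+o(1)\le2\sqrt{2C_4Y}+o(1).
\end{gather*}
The remaining times have measure at most $\epsilon\tau+o(\tau)$. Integrating, and then
letting $\epsilon,\eta\to0$, we find $\int\zeta^2d\mu(\tau)\le2C_4+o(1)$. By
(\ref{trE}) and (\ref{mult}), at time $\tau$,
\begin{equation}\label{mom2}
\|TM_\zeta\|_{HS}^2\le4C_4+o(1).
\end{equation}

\paragraph{A cubic moment.}
Take $\gamma=(\eta+\zeta)^{1/3}$ in (\ref{weight}), and call the resulting weight
$\tilde\ph$. This choice is allowed, because $r\gamma'/\gamma\le(1+s)/3\le s$. We have
$T_{\tilde\ph}(0)\to0$. On $[\epsilon\tau,\tau]$ we have
$|\tilde\ph-\ph\gamma|\le C_{\epsilon,\eta}(1-\ph)$. By (\ref{trE}) and (\ref{core}),
$T_{\tilde\ph}-TM_\gamma\to0$ there in Hilbert-Schmidt norm.

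At good times, Proposition \ref{rigid} now shows that the function $Q$ of
$T_{\tilde\ph}$ equals
\[
\tfrac12\big(2c_j\gamma(q_j)\big)^4\big(e^{-|r-q_j|}-e^{-2|r-q_j|}\big)+o(1)
\]
at bounded distance from $q_j$. By (\ref{cone}), $\zeta=\xi$ there, and so
$k_2\ge r^{-s}\gamma'/\gamma^2=1/(3\tau\gamma^4)$. Since $Q\ge0$ everywhere,
$\tau\int_3^\infty k_2Q\,dr\ge\frac83C_4-o(1)$ at these times. Then (\ref{m2}) gives
$\tr T_{\tilde\ph}(\tau)^3\ge8C_4-o(1)$. By (\ref{mult}), the commutator of $T$ and
$M_\gamma$ tends to zero in Hilbert-Schmidt norm. Letting $\eta\to0$, we obtain at
time $\tau$
\begin{equation}\label{mom3}
\tr(T^3M_\zeta)\ge8C_4-o(1).
\end{equation}

\paragraph{Separation.}
Since $\tr T^4\to16C_4$, relations (\ref{mult}), (\ref{mom2}) and (\ref{mom3}) give
\begin{equation}\label{vel}
\|(2M_\zeta-T)T\|_{HS}^2\le16C_4-32C_4+16C_4+o(1)=o(1).
\end{equation}
This holds as $\tau\to\infty$ through all values. For the eigenfunction of
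$\lambda_j^+$, with $c_j>0$, it implies
\begin{equation}\label{loc}
\|(2\zeta-\lambda_j^+)f_j'\|_{L^2}+\|(2\zeta-\lambda_j^+)f_j\|_{L^\infty}\to0 .
\end{equation}
Consider two such eigenfunctions. If $c_j\ne c_l$, multiply $W_{jl}$ by
$\lambda_j^+-\lambda_l^+=(2\zeta-\lambda_l^+)-(2\zeta-\lambda_j^+)$. Then (\ref{loc})
shows that $W_{jl}\to0$ in $L^2$. If $c_j=c_l$, then (\ref{WN}) shows that
$W_{jl}\to0$ in $L^2(I)$, uniformly over unit intervals, because
$|N_{jl}|\le|\lambda_j|+|b_j|$.

For all pairs, $\int W_{jl}^2\,dr\le4\lambda_j^2\lambda_l^2$. The $\ell^2$ convergence of
the spectrum therefore makes the tail of the sum (\ref{Gamma}) uniformly small. Thus
$\Gamma_*(\tau)\to0$, and Proposition \ref{rigid} applies at all times.

That proposition gives $T\ee_{q_j}-2c_j\ee_{q_j}\to0$. Applying (\ref{vel}) to
$\ee_{q_j}$ and using (\ref{cone}), we get $x(q_j)/\tau\to c_j$. We also have
$q_j^su(q_j)\to c_j$. The Green's function reproduces point values in the energy inner
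product, and $(q_jq_l)^sG(q_j,q_l)\to\frac12\delta_{jl}$. Expanding one more square
completes the proof of the main result.

\begin{theorem}\label{main}
Let $n\ge2$, and consider a conservative solution of energy $E$, with rotation
allowed when $n=2$. There are numbers $c_1\ge c_2\ge\dots\ge0$ with $E=2\sum c_j^2$ and,
for each $c_j>0$, a radius $q_j(t)$, such that as $t\to\infty$
\[
q_j(t)\sim\Big(\frac{n+1}2\,c_jt\Big)^{2/(n+1)},\qquad
|q_j(t)-q_l(t)|\to\infty\quad(j\ne l),
\]
and, for every $N$,
\[
\Big\|\mathbf u(t)-\sum_{j\le N,\ c_j>0}2c_j\,q_j(t)^s\,G(\cdot,q_j(t))\,\hat{\mathbf r}\Big\|^2
\longrightarrow2\sum_{j>N}c_j^2 .
\]
The rotational energy and the mass of the defect $\vartheta$ tend to zero.
\end{theorem}

\section{Conclusions}

The emergence of circular peakons seen in the simulations of \cite{HPS} holds for all
conservative solutions. In detail:
\begin{itemize}
\item The expanding peakons carry the whole energy. None stays near the center or in a
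slowly spreading wake.
\item Rotational energy is converted completely into radial motion. This applies, in
particular, to a flow that starts as a pure rotation.
\item The numbers $2c_j$ are limits of eigenvalues. By (\ref{major}), the spectrum at a
finite time bounds the final energy of the $N$ leading peakons from below, up to
$O(t^{-\delta})$.
\end{itemize}
We have not settled the following questions:
\begin{itemize}
\item Are conservative solutions unique after a collapse to the center?
\item Are the positive $c_j$ distinct, and can they be computed from the initial data
alone?
\item Is the finite-dimensional peakon system of \cite{HPS} integrable?
\end{itemize}

\section{Appendix: Existence of conservative solutions}

Let the initial velocity have finite energy, and let
$\int(1+r^{-1})\,d|\ell_0|<\infty$. We use the square root of the Jacobian as unknown,
following Lenells [2007] \cite{Le} and Preston [2021] \cite{Pr}. We regularize by a
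small auxiliary density, as Grunert, Holden and Raynaud [2012] \cite{GHR} do on the
line.

\paragraph{Approximate solutions.}
Work on $0<y<1/\epsilon$. Replace $V$ by $V(y+\epsilon)$, also in $u^2=Vv^2$. Replace
$G_0$ and $G_\infty$ by the corresponding solutions that vanish at $0$ and at
$1/\epsilon$. Restrict $\ell_0$ to $[\epsilon,1/(2\epsilon)]$, and approximate $v_0$ in
the energy norm by $v_0^\epsilon\in C_c^\infty(0,1/\epsilon)$.

For a complex function $F(z,t)$ of the label $z\in(0,1/\epsilon)$, put
$y=\int_0^z|F|^2$ and $v=y_t$. Let $\nu$ and $\ell$ be the images of $4|F_t|^2dz$ and
$\ell_0$ under $z\mapsto y$. Solve
\[
F_{tt}=\tfrac12\cC F,\qquad F(0)=1,\qquad 2F_t(0)=\partial_yv_0^\epsilon+i\epsilon .
\]
When (\ref{wl}) and (\ref{AC}) are written as integrals over labels, $\cC$ is a locally
Lipschitz map from $(F,F_t)\in L^2\times L^2$ to $L^\infty$, on the set where
$y(\epsilon)>0$. So there is a local solution. It satisfies
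\[
v_{tz}=2|F_t|^2+\cC|F|^2=\partial_z\cA,\qquad (4|F_t|^2)_t=2\cC v_z .
\]
These are the Lagrangian forms of the first two equations (\ref{sys}), and the third
holds by construction. The outer endpoint stays fixed, since it starts at rest and its
acceleration is a bounded multiple of $G_\infty(y)$.

The rotational energy is $\iint G(r,\bar r)(r\bar r)^{-1}d\ell\,d\ell$. Its derivative
is $2\int v(w/r)_y\,d\ell$, with one-sided derivatives averaged at atoms. By the product
rule for functions of bounded variation, (\ref{force}) remains valid with this
convention, and the derivative equals $-2S_w[v]$. So (\ref{energy}) shows that the total
energy $E^\epsilon$ is conserved. Our hypothesis on $\ell_0$ and the boundedness of $G$
for $n=2$ give $E^\epsilon\to E$.

The quantity $\operatorname{Im}(\bar FF_t)=\epsilon/2$ is also conserved. Hence $F\ne0$,
and the Cauchy-Schwarz inequality gives $y(\epsilon,t)\ge\epsilon^4/E^\epsilon$. Thus
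$\cC$ stays bounded and the solution is global.

\paragraph{The limit.}
On compact subsets of $y>0$, the functions $\cA$, $\cC$, $w$ and $\sigma$ are bounded
uniformly in $\epsilon$, and $\sigma$ has uniformly bounded variation. Along a
subsequence, $v$ converges locally uniformly. For every $t$, $\nu$ and $\ell$ converge
vaguely on $(0,\infty)$, and $w$, $\sigma$ converge almost everywhere. The limit $w$ has
finite energy, so it is given by (\ref{wl}).

No energy escapes to infinity. Indeed, the first bound in (\ref{far}) is uniform, and the
flux in (\ref{energy}), averaged over $\Lambda<r<\Lambda+1$, is $O(\Lambda^{-s})$ as
$\epsilon\to0$. The terms $u^2$ and $w^2$ cannot concentrate at the origin, since
$v^2\le E^\epsilon y$ and $w$ is bounded by the energy. Let $\nu(\{0\})$ be the energy
that concentrates there in $\nu$ and $\sigma^2dy$ together.

Because $yV$ is integrable at $0$, the approximate $G_0$ converge in $C^1$ up to $y=0$,
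where $\partial_yG_0$ and $G_0/y$ agree. Both kinds of concentrated energy therefore enter
$S_<[G_0]$ with the same factor $\frac12\partial_yG_0(0)$. So $\cA$ and $\cC$ converge
almost everywhere to (\ref{AC}), and the limit is a conservative solution.

\paragraph{Vanishing of the defect.}
First put $\Xi=\kappa\,\Xi_0(y/\kappa)$ in (\ref{virial}), where $\Xi_0$ has slope $1$ at
the origin. Let $\kappa\to0$. By Hardy's inequality, $v/y\in L^2$, so only
$\frac12\int\nu(\{0\})\,dt$ survives. Thus $\nu(\{0\})=0$ for almost every $t$.

Next fix a compact subset of $y>0$ and a short time interval, of length independent of
$\epsilon$. Along the particles that meet this set, $\cC$ is uniformly bounded. Hence
$|F|^2+|F_t|^2$ changes by a bounded factor, and the times at which $|F|\le|F_t|/N$ have
measure $O(1/N)$. The densities $4|F_t/F|^2$ of the approximate measures $\nu$ are
therefore locally uniformly integrable in $(y,t)$. Consequently
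$\nu=(D^2+\rho^2)\,dy$ for almost every $t$, with some function $\rho\ge0$.

Finally, for $0<y_1<y_2$ put
\[
d=y_2-y_1,\quad [v]=v(y_2)-v(y_1),\quad [\nu]=\nu((y_1,y_2)),\quad
\mathfrak g=d\,[\nu]-[v]^2\ge0 .
\]
The operator $\mathcal D=\partial_t+v(y_1)\partial_{y_1}+v(y_2)\partial_{y_2}$ sends $d$,
$[v]$ and $[\nu]$ to
\[
[v],\qquad \tfrac12[\nu]+\int_{y_1}^{y_2}\cC\,dy,\qquad 2\int_{y_1}^{y_2}\cC D\,dy .
\]
By DiPerna and Lions [1989] \cite{DL}, bounded solutions of transport equations with a
velocity in $L^1_tW^{1,1}_{\rm loc}$ and locally integrable sources obey the chain rule.
Let bars denote means over $(y_1,y_2)$. Then
$\mathcal D\mathfrak g=2d\int_{y_1}^{y_2}(\cC-\bar\cC)(D-\bar D)\,dy$, and so
\[
\mathcal D\sqrt{\mathfrak g}\le d^{1/2}\|\cC-\bar\cC\|_{L^2(y_1,y_2)} .
\]
Test this against $\chi(y_1)\eta_\kappa(d)/d$, where now
$0\le\chi\in C_c^\infty(0,\infty)$ and $\eta_\kappa$ is a mollifier supported in
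$(\kappa,2\kappa)$. As $\kappa\to0$, the right side contributes nothing, and
$\sqrt{\mathfrak g}/d\to\rho$ locally in $L^2$. The terms containing $[v]$, $D(y_1)$ and
$D(y_2)$ equal
\[
\int\chi D\rho\,dy\int_0^\infty\partial_z\big(z\eta_\kappa(z)\big)\,dz+o(1)=o(1).
\]
Since the initial defect is zero, for almost every $t$
\[
\int\chi\rho(t)\,dy\le\int_0^t\!\!\int\chi_y\,v\rho\,dy\,dt .
\]
Let $\chi\to1$ with $|\chi_y|\lesssim1/y$. As $\rho v/y$ is integrable, the right side
tends to zero. Thus $\rho=0$, and we have reached the following statement.

\begin{theorem}\label{exist}
Let $\mathbf u_0\in H^1(\R^n)$ be radial, or let $n=2$ and let $\mathbf u_0\in H^1$ be
rotationally symmetric with $\int(1+r^{-1})\,d|\ell_0|<\infty$. There is a global
conservative solution with initial value $\mathbf u_0$ and energy $\|\mathbf u_0\|^2$,
whose defect vanishes for almost every $t$. It is a weak solution of {\rm(\ref{EP})}, and
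it resolves into peakons as in Theorem \ref{main}.
\end{theorem}

\end{document}
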